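# Four squares of primes suffice in every number field

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

1. Introduction and statement of results
2. A model for the primes
3. Counting points on the quadric
4. Evaluation of the main term
5. Averaging over rotations
6. Proof of Theorem 1
7. Linear and bilinear forms: Preparations
8. The bilinear form with a moving frequency
9. Estimation of $\|g\|$: Conclusion

## 1. Introduction and statement of results

Lagrange showed that four squares are enough to represent any positive integer. The theorem is not peculiar to the rationals, for Siegel [Si] proved that in any number field the totally positive numbers are sums of four squares. Much greater difficulties appear when the variables are required to be prime. Hua [Hu] represented all large $n\equiv5\pmod{24}$ by five squares of primes, and the circle method with prime variables was carried over to number fields by Mitsui [Mi2] and Körner [Kö]. Four variables are out of reach of that method, since even square-root cancellation in the exponential sums leaves an error as large as the main term.

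Over the rationals, Brüdern and Fouvry [BF] solved Lagrange's equation in almost primes and Sun [Su] solved it with two of the variables prime. Very recently Green and Peluse [GP] published a proof that every large $n\equiv4\pmod{24}$ is a sum of four squares of primes. They report a related proof found at the same time by Ding, Li, Liu, Sun and Zhao.

Here we settle the problem for an arbitrary number field $K$. Let $\mathcal O$ be its ring of integers and $\mathrm N$ the absolute norm. An element $\pi\in\mathcal O$ is *prime* if it generates a nonzero prime ideal. We call $n\in\mathcal O$ *admissible* if it is positive at every real place and is a sum of four squares of units in every completion $\mathcal O_{\mathfrak p}$.

THEOREM 1. *Every admissible $n$ of sufficiently large norm can be written as*

$$(1.1)\qquad n=\pi_1^2+\pi_2^2+\pi_3^2+\pi_4^2$$

*with totally positive primes $\pi_i\in\mathcal O$. The number of such representations is at least*

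$$(1.2)\qquad \mathrm Nn\,\exp\big(-C(\log\log \mathrm Nn)^2\big),$$

*where $C$ depends only on $K$.*

*Remarks.* Nothing is assumed about the degree, the signature or the class number. The local condition is a restriction only if $\mathfrak p\mid2$ or $\mathrm N\mathfrak p=3$. Indeed, in a finite field of odd order at least seven each nonzero element is a sum of two nonzero squares, the field of order five is checked directly, and Hensel's lemma lifts the solutions. For $K=\mathbb Q$ the condition is $n\equiv4\pmod{24}$.

In $\mathbb Z_2[i]$ the squares of units are exactly the numbers congruent to $\pm1$ modulo $4+4i$. This gives a concrete case.

COROLLARY. *Every Gaussian integer $a+bi$ of large norm with $2\mid a$ and $4\mid b$ is a sum of four squares of Gaussian primes.*

Our proof has three parts. The first is the averaging device of [GP], which we follow closely in Section 5. One looks only at solutions for which $\pi_1^2+\pi_2^2$ and $\pi_3^2+\pi_4^2$ have many prescribed prime factors; a related choice occurs in [Su]. Such solutions can be rotated in many ways. This allows one to replace the primes by a sieve model, provided that the difference is small in the Gowers norm $U^3$.

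The second part is the count of solutions for the model, in Sections 3 and 4. For this we need the distribution of the points of the quadric in residue classes, uniformly in the modulus. We treat all signatures at once by the spectral gap for quaternions of norm one, in the manner of [COU] and [GN].

The third part is the bound for the Gowers norm, which has to save more than any power of the logarithm. Over $\mathbb Q$ the authors of [GP] could quote such a bound, resting on the quasipolynomial inverse theorem. Gowers norms of primes in number fields have been studied by Kai [Ka2], also through inverse theorems and nilsequences. We prove what we need directly, in Sections 7–9. As in Gowers [Go], a large norm supplies for many shifts $u$ a frequency $\xi(u)$ at which $g(x)g(x+u)$ has a large Fourier coefficient, $g$ being the difference in question. We show that the bilinear structure of the primes forces $\xi(u)$ to be essentially constant on a large set. After that only ordinary exponential sums remain. The outcome is a degree lowering in the sense of Peluse [Pe]. We use no inverse theorem, and we do not need to know that exceptional zeros are absent.

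## 2. A model for the primes

Let $d=[K:\mathbb Q]$ and $K_\infty=K\otimes\mathbb R$, with the norm $|x|=\max_\sigma|\sigma x|$ and with the measure which gives $\mathcal O$ covolume one. Put $\psi(x)=\exp(2\pi i\operatorname{Tr}x)$ and let $\mathcal O^\vee$ be the dual lattice. On the torus $\mathbb T=K_\infty/\mathcal O^\vee$ we use the probability measure, and $\|\theta\|$ is the distance from $\theta$ to $\mathcal O^\vee$. Note that $\|m\theta\|\le|m|\,\|\theta\|$ for $m\in\mathcal O$. All constants may depend on $K$. The positive constants $c,C$ may change from line to line, whereas numbered constants are fixed.

We may multiply $n$ by the square of a totally positive unit, so we assume that all its conjugates have the same order of magnitude. Put

$$Y=|n|^{1/2},\qquad X=Y^d,\qquad L=\log Y .$$

Thus $\mathrm Nn\asymp X^2$, and $Y$ is large. Choose $\nu\in K_\infty$, positive at the real places, with $\nu^2=n$. Fix a smooth function $0\le w\le1$ on $K_\infty$ supported in $|x-\frac12|<\frac1{10}$ with $w(\frac12)=1$. If $w(x/\nu)\neq0$ then $x$ is totally positive, $|x|\le \frac35Y$, and all conjugates of $x$ are $\asymp Y$. The squares of two such numbers never add up to zero.

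Let $\Lambda'(x)=\log\mathrm Nx$ if $x$ is prime and $\Lambda'(x)=0$ otherwise. By the Landau–Page theorem at most one primitive real ray class character $\chi$, of conductor $\mathfrak f$ with $\mathrm N\mathfrak f\le\exp(c\sqrt L)$, has a real zero $\beta_0>1-c/\sqrt L$. If it exists then $\mathrm N\mathfrak f\to\infty$ with $Y$. On totally positive $x$ it is a primitive character modulo $\mathfrak f$. We quote Mitsui's prime number theorem [Mi1] in the form which retains this zero [Ka1].

LEMMA 2.1. *Let $\mathcal C$ be a convex set of totally positive points with $|x|\le Y$. If $\mathrm N\mathfrak q\le\exp(c\sqrt L)$ and $(a,\mathfrak q)=1$ then*

$$\sum_{\substack{x\in\mathcal C\\ x\equiv a\ (\mathfrak q)}}\Lambda'(x)=\frac{\kappa}{\varphi(\mathfrak q)}\int_{\mathcal C}\big(1-\chi(a)(\mathrm Nx)^{\beta_0-1}\big)\,dx+O\big(Xe^{-c\sqrt L}\big).$$

*Here $\kappa>0$ depends only on $K$, and the term with $\chi$ is present only if $\chi$ exists and $\mathfrak f\mid\mathfrak q$.*

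Put $z=\exp(L^{1/10})$ and $z_1=\exp(L^{1/20})$. If $\chi$ exists and $\mathrm N\mathfrak f\le z_1$ we put $z_*=z$. In the contrary case we put $z_*=z_1$ and agree from now on that $\chi=0$ and $\mathfrak f=(1)$. In either case

$$(2.1)\qquad \mathrm N\mathfrak f=z_*^{\,o(1)} .$$

Let $P$ be the product of the prime ideals of norm at most $z$, and let $v=\prod_{\mathfrak p\mid P}(1-1/\mathrm N\mathfrak p)$. We define

$$f(x)=\Lambda'(x)\,w(x/\nu),$$

$$f^\sharp(x)=\kappa v^{-1}\,1_{(x,P)=1}\,\big(1-\chi(x)(\mathrm Nx)^{\beta_0-1}\big)\,w(x/\nu),$$

and $g=f-f^\sharp$. All three functions are real and $O(L)$.

Brun's pure sieve suffices for handling the model. With $s=\lceil\sqrt L\rceil$ we have

$$(2.2)\qquad 1_{(x,P)=1}=\sum_{\substack{\mathfrak d\mid(x,P)\\ \omega(\mathfrak d)<s}}\mu(\mathfrak d)+O\Big(\sum_{\substack{\mathfrak d\mid(x,P)\\ \omega(\mathfrak d)=s}}1\Big).$$

The ideals occurring here satisfy $\mathrm N\mathfrak d\le z^s=Y^{o(1)}$, and for any fixed $B$

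$$(2.3)\qquad \sum_{\mathfrak d\mid P,\ \omega(\mathfrak d)\ge s}\frac{B^{\omega(\mathfrak d)}}{\mathrm N\mathfrak d}\le\sum_{j\ge s}\frac{(B\log L)^j}{j!}\ll e^{-2\sqrt L}.$$

LEMMA 2.2. *Let $q$ be a positive integer with $q^d\le z_*$. For any $a\in\mathcal O$ and any convex set $\mathcal C$ we have*

$$\sum_{x\in\mathcal C,\ x\equiv a\ (q)}g(x)\ll Xe^{-c\sqrt L}.$$

*Proof.* If $(a,q)\ne1$ both $f$ and $f^\sharp$ vanish on the class. Otherwise we remove $w$ by cutting $\mathcal C$ into small cubes. We split the sum of $f^\sharp$ into reduced classes $b$ modulo $\mathfrak q=[q,\mathfrak f]$ and apply (2.2) to the primes not dividing $\mathfrak q$. By counting lattice points and using (2.3), each class gives the main term of Lemma 2.1. The sum of $\chi(b)$ over these classes vanishes unless $\mathfrak f\mid q$. Hence the total agrees with the main term for $f$. An exceptional character which was left out of the model has a conductor too large to divide $q$. □

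We put

$$A(u,\xi)=\sum_{x\in\mathcal O}g(x)g(x+u)\psi(\xi x),\qquad \|g\|^8=X^{-4}\sum_{u\in\mathcal O}\int_{\mathbb T}|A(u,\xi)|^4\,d\xi .$$

Thus $\|g\|$ is the normalized $U^3$ norm of $g$. The proof of the next statement is deferred to Sections 7–9.

PROPOSITION 2.3. *We have $\|g\|^8<\exp(-L^{1/30})$.*

Two facts about divisors will be needed more than once.

LEMMA 2.4. *Fix $B\ge1$. If $Z\ge2$, $q\le Z^{1/2}$ and $(a,q)=1$ then*

$$\sum_{\substack{0<|m|\le Z\\ m\equiv a\ (q)}}\tau(\mathrm Nm)^B\ll (Z/q)^d(\log Z)^{C},$$

*where the constants depend also on $B$.*

*Proof.* By [FI, Lemma 2.2], for fixed $k\geq 2$ each positive integer $t$ has a divisor $e\le t^{1/k}$ with $\tau(t)\le(2\tau(e))^{k\log k/\log2}$. We take $k=2d$ and $t=\mathrm Nm$, so $e\le Z^{1/2}$ and $(e,q)=1$. If $e\mid\mathrm Nm$ then $e$ divides the norm of the ideal $(m,e)$. Since $e\mathcal O$ has at most $\tau(e)^d$ ideal divisors, the number of $m$ in our sum with $e\mid\mathrm Nm$ is $O((Z/q)^d\tau(e)^d/e)$. It remains to sum over $e$. □

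Let $r(m)$ be the number of solutions of $a^2+b^2=m$ in $a,b\in\mathcal O$ of size $O(Y)$. In any fixed number field an integral ideal has $O(L^C)$ generators of size $O(Y)$. Factoring $m=(a+ib)(a-ib)$ in $K(i)$ we therefore get

$$(2.4)\qquad r(m)\ll\tau(\mathrm Nm)^CL^C\quad\text{if } m\ne0,\qquad r(0)\ll X .$$

## 3. Counting points on the quadric

Let $S$ denote the variety $x_1^2+x_2^2+x_3^2+x_4^2=n$. For a locally constant function $\phi$ on $\mathcal O_{\mathfrak p}^4$ we define the density

$$\sigma_{\mathfrak p}(\phi)=\lim_{k\to\infty}(\mathrm N\mathfrak p)^{-3k}\sum_{x\in S(\mathcal O/\mathfrak p^k)}\phi(x).$$

We identify $x$ with a Hamilton quaternion of reduced norm $n$, and we let $G$ be the algebraic group over $K$ of quaternions of norm one. For odd $\mathfrak p$ the integral quaternions form a matrix ring, so that

$$(3.1)\qquad \sigma_{\mathfrak p}(1)=\big(1-(\mathrm N\mathfrak p)^{-2}\big)\sum_{0\le j\le v_{\mathfrak p}(n)}(\mathrm N\mathfrak p)^{-j}.$$

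For $\mathfrak p\mid2$ we have $\sigma_{\mathfrak p}(1)\ll1$. If the algebra splits at $\mathfrak p$ this follows by passing to a maximal order. If it does not, the form is anisotropic and admissibility shows that $v_{\mathfrak p}(n)$ is bounded.

PROPOSITION 3.1. *Let $q$ be a positive integer and let $\phi=\prod\phi_{\mathfrak p}$, where $|\phi_{\mathfrak p}|\le1$, $\phi_{\mathfrak p}$ has period $q$, and $\phi_{\mathfrak p}=1$ for $\mathfrak p\nmid q$. Let $F$ be a function on $K_\infty^4$, supported in $|y_i|\le1$, which is $O(1)$ together with its first derivatives. Then*

$$(3.2)\qquad \sum_{x\in S(\mathcal O)}\phi(x)F(x/\nu)=\mathrm Nn\;I(F)\prod_{\mathfrak p}\sigma_{\mathfrak p}(\phi_{\mathfrak p})+O\big(q^CX^{2-c}\big),$$

*where $I(F)$ is the integral of $F$ over $G(K_\infty)$ with respect to a Haar measure independent of $n$.*

*Proof.* By the Hasse–Minkowski theorem there is a point $x_0\in S(K)$, and $S=x_0G$. On the adelic points $S(\mathbb A)$ put

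$$\Phi(x)=F(x_\infty/\nu)\prod_{\mathfrak p}\phi_{\mathfrak p}(x_{\mathfrak p})1_{S(\mathcal O_{\mathfrak p})}(x_{\mathfrak p}),$$

and on $G(\mathbb A)$ put $\Phi_0(t)=\Phi(x_0t)$. The left side of (3.2) is the sum of $\Phi$ over $S(K)$. The differential form $dx/d(x_1^2+\dots+x_4^2)$ is invariant under $G$, so it induces the Tamagawa measure on $G(\mathbb A)$, whatever $n$ and $x_0$ may be. Its local measures give the densities $\sigma_{\mathfrak p}$, and the dilation by $\nu$ multiplies its archimedean measure by $\mathrm Nn$. Hence the main term in (3.2) is $\int\Phi_0$ divided by the volume of $G(K)\backslash G(\mathbb A)$.

Let $U$ be the group of integral finite adelic points of $G$ congruent to $1$ modulo $q$. For $0<\eta<1$ choose $b\ge0$ on $G(\mathbb A)$ of integral one, with $b\ll(q/\eta)^C$, supported in the product of $U$ and an $\eta$-neighbourhood of $1$ in $G(K_\infty)$. By (2.4) there are $O(X^{2+\varepsilon})$ points of $S(\mathcal O)$ of size $O(Y)$. Therefore our sum differs by $O(\eta X^{2+\varepsilon})$ from

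$$\iint b(t_1)b(t_2)\sum_{x\in S(K)}\Phi(t_1^{-1}xt_2)\,dt_1\,dt_2=\langle R(\Phi_0)B,B'\rangle .$$

Here $R$ is the right regular representation on $L^2(G(K)\backslash G(\mathbb A))$,

$$B(t)=\sum_{\gamma\in G(K)}b(\gamma t),\qquad B'(t)=B(x_0tx_0^{-1}).$$

Conjugation by $x_0$ preserves $G(K)$ and the measure. So both $B$ and $B'$ have integral one and $L^2$ norm $O((q/\eta)^C)$. Their projections on the constants produce the main term.

Let $\pi=\otimes\pi_v$ be an irreducible constituent of the orthogonal complement of the constants, and let $\mathfrak p$ be a prime at which the algebra splits. By strong approximation, the Jacquet–Langlands correspondence [JL] and the bound of Gelbart and Jacquet [GJ] (see [BB] for a stronger one), the smooth matrix coefficients of $\pi_{\mathfrak p}$ lie in $L^{4+\varepsilon}$. By [CHH] it follows that $\pi_{\mathfrak p}\otimes\bar\pi_{\mathfrak p}$ is weakly contained in the regular representation $\lambda$ of $G(K_{\mathfrak p})$.

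We majorize $|\Phi_{0,\mathfrak p}|$ by the characteristic function $T_{\mathfrak p}$ of those $t$ for which $x_0t$ lies in a fixed maximal order containing the integral quaternions. Cauchy's inequality applied to matrix coefficients gives

$$\|\pi_{\mathfrak p}(\Phi_{0,\mathfrak p})\|^2\le\|T_{\mathfrak p}\|_1\,\|(\pi_{\mathfrak p}\otimes\bar\pi_{\mathfrak p})(T_{\mathfrak p})\|\le\|T_{\mathfrak p}\|_1\,\|\lambda(T_{\mathfrak p})\| .$$

Put $k=v_{\mathfrak p}(n)$. Up to the normalization of measure, $\lambda(T_{\mathfrak p})$ is the Hecke operator which sums over the vertices at distances $k,k-2,\dots$ in the Bruhat–Tits tree. That operator has degree at least $(\mathrm N\mathfrak p)^k$ and $\ell^2$ norm $(k+1)(\mathrm N\mathfrak p)^{k/2}$. Hence

$$\|\pi_{\mathfrak p}(\Phi_{0,\mathfrak p})\|\le(k+1)^{1/2}(\mathrm N\mathfrak p)^{-k/4}\|T_{\mathfrak p}\|_1 .$$

At the other places we use the $L^1$ norm. The product of all the $L^1$ norms is $O(X^{2+\varepsilon})$ by (3.1), and the nonsplit primes divide $n$ to a bounded power. Thus $\|\pi(\Phi_0)\|\ll X^{3/2+\varepsilon}$. The total error is $O(\eta X^{2+\varepsilon}+(q/\eta)^CX^{3/2+\varepsilon})$, and we take for $\eta$ a small negative power of $X$. □

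## 4. Evaluation of the main term

Put $J=\lceil C_1\log L\rceil$, where $C_1$ will be chosen in Section 6. We select $2J$ rational primes $\ell\equiv1\pmod4$ in $(L^2,2L^2]$ which are unramified in $K$ and prime to $n\mathfrak f$. This is possible because only $O(L)$ primes are excluded. Let $W$ be the product of $J$ of them and $W'$ the product of the others. Put

$$(4.1)\qquad \Delta=WW'=\exp\big(O((\log L)^2)\big),\qquad V=X^2\Delta^{-d}.$$

For each $\ell$ fix a factorization $\ell=\varpi_\ell\bar\varpi_\ell$ in $\mathbb Z[i]$. Taking one factor for each $\ell\mid W$ we obtain a set $\mathcal Z$ of $2^J$ Gaussian integers of norm $W$, no two of which are associates. In the same way $W'$ gives a set $\mathcal Z'$.

We write $\mathcal O[i]$ for $\mathcal O\otimes\mathbb Z[i]$, so $i$ is a formal symbol even when $-1$ is a square in $K$. Let $S(\zeta,\zeta')$ be the set of $x\in S(\mathcal O)$ with

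$$(4.2)\qquad x_1+ix_2\in\zeta\,\mathcal O[i],\qquad x_3+ix_4\in\zeta'\,\mathcal O[i].$$

The first condition says that $x_1+\iota x_2\equiv0\pmod W$ for a certain rational root $\iota$ of $-1$ modulo $W$. The second is similar. Our object of study is

$$T(f_1,f_2,f_3,f_4)=4^{-J}\sum_{\zeta\in\mathcal Z}\sum_{\zeta'\in\mathcal Z'}\ \sum_{x\in S(\zeta,\zeta')}f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4).$$

PROPOSITION 4.1. *We have $T(f^\sharp,f^\sharp,f^\sharp,f^\sharp)\gg VL^{-C}$, with $C$ independent of $C_1$.*

*Proof.* Fix $\zeta,\zeta'$ and leave aside the factor $(\kappa/v)^4\gg1$. Multiplying out the terms with $\chi$ we get, up to sign, one sum for each $E\subset\{1,2,3,4\}$. If $\chi=0$ only $E=\emptyset$ occurs. The sum attached to $E$ has the smooth weight

$$F_E(y)=\prod_{i=1}^4 w(y_i)\prod_{i\in E}\mathrm N(\nu y_i)^{\beta_0-1},\qquad 0\le F_E\le F_\emptyset .$$

At a prime $\mathfrak p\mid P$ it has a weight $\phi_{\mathfrak p,E}$. This is the characteristic function of the quadruples of units, restricted by (4.2) if $\mathfrak p\mid\Delta$, and multiplied by $\prod_{i\in E}\chi_{\mathfrak p}(x_i)$ if $\mathfrak p\mid\mathfrak f$.

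We examine the densities. If $\mathfrak p$ is odd, $a\not\equiv0$, and $\chi'$ is any multiplicative character, then the sum of $\chi'(x)$ times an additive character of $ax^2$, over $x\not\equiv0\pmod{\mathfrak p}$, is at most $2(\mathrm N\mathfrak p)^{1/2}$. Detecting the equation by additive characters and applying Hensel's lemma we find, for $\mathfrak p\nmid2\Delta$,

$$(4.3)\qquad \sigma_{\mathfrak p}(\phi_{\mathfrak p,\emptyset})=1+O(1/\mathrm N\mathfrak p),$$

$$(4.4)\qquad \sigma_{\mathfrak p}(\phi_{\mathfrak p,E})\ll1/\mathrm N\mathfrak p\qquad\text{if }\mathfrak p\mid\mathfrak f,\ E\neq\emptyset .$$

For the primes of bounded norm, including those above $2$, admissibility and Hensel's lemma give $\sigma_{\mathfrak p}(\phi_{\mathfrak p,\emptyset})\gg1$ uniformly in $n$. If $\mathfrak p\mid W$ there are $\mathrm N\mathfrak p-1$ choices for $x_1,x_2$ and $\mathrm N\mathfrak p+O(1)$ choices for $x_3,x_4$ modulo $\mathfrak p$, and symmetrically for $W'$. Therefore

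$$(4.5)\qquad \prod_{\mathfrak p\mid\Delta}\sigma_{\mathfrak p}(\phi_{\mathfrak p,E})\sim\Delta^{-d}.$$

We keep the conditions at the primes dividing $2\Delta\mathfrak f$ as congruences. For the other primes of $P$ we apply (2.2) to $x_1x_2x_3x_4$. By (3.1) and (4.3) the condition $\mathfrak p\mid x_1x_2x_3x_4$ has density $O(1/\mathrm N\mathfrak p)$. There are $Y^{o(1)}$ terms, each with modulus $Y^{o(1)}$, so Proposition 3.1 evaluates all of them. By (2.3) we may discard the remainder in (2.2) and complete the sum over $\mathfrak d$. The sum attached to $E$ thus equals

$$\mathrm Nn\;I(F_E)\prod_{\mathfrak p\mid P}\sigma_{\mathfrak p}(\phi_{\mathfrak p,E})\prod_{\mathfrak p\nmid P}\sigma_{\mathfrak p}(1)+O\big(X^2e^{-\sqrt L}\big).$$

Since $(\frac12,\frac12,\frac12,\frac12)$ lies on $G$ we have $I(F_\emptyset)>0$. By (3.1), (4.3) and (4.5) the main term for $E=\emptyset$ is $\gg VL^{-C}$, and by (4.1) it dominates the error. The conductor of a real character is squarefree away from $2$ and bounded at $2$. Hence (4.4) shows that each of the other main terms is smaller by a factor $O((\mathrm N\mathfrak f)^{-1/2})=o(1)$. □

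## 5. Averaging over rotations

The following is the analogue of Proposition 1.2 of [GP], and it is proved by their argument.

PROPOSITION 5.1. *Let each $f_i$ be either $f^\sharp$ or $g$, at least one being $g$. Then*

$$T(f_1,f_2,f_3,f_4)\ll VL^{C}\big(2^{-J}+\Delta^{2d}\|g\|\big)^{1/2},$$

*with $C$ independent of $C_1$.*

*Proof.* By symmetry we may suppose that $f_1$ or $f_2$ is $g$. For $h=h_1+ih_2\in\mathcal O[i]$ put

$$Q(h)=h_1^2+h_2^2,\qquad F(h)=f_1(h_1)f_2(h_2),\qquad U(h)=2^{-J}\sum_{\zeta\in\mathcal Z}F(\zeta h).$$

Define $U'$ in the same way from $f_3,f_4$ and $\mathcal Z'$. Then

$$T=\sum_{WQ(h)+W'Q(h')=n}U(h)U'(h').$$

In every nonzero term $Q(h)Q(h')\ne0$, and $h$ belongs to the set $\mathcal H$ of solutions of $WQ(h)\equiv n\pmod{W'}$. Since $U'\ll L^2$, Cauchy's inequality gives

$$T^2\ll L^4\sum_{h\in\mathcal H}U(h)^2\sum_{\substack{Wm+W'm'=n\\ mm'\neq0,\ |Wm|\ll Y^2}}r(m)r(m')^2 .$$

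Here $m$ lies in a reduced class modulo $W'$ and $m'$ in a reduced class modulo $W$. By $r(m)r(m')^2\le r(m)^3+r(m')^3$, together with (2.4) and Lemma 2.4, the last sum is $O(VL^C)$.

Now we open $U(h)^2$ as an average over $\zeta_1,\zeta_2\in\mathcal Z$. For fixed $\zeta_1$ the point $x_1+ix_2=\zeta_1h$ runs over at most $\Delta^d$ residue classes modulo $\Delta$. Each class has $O(X^2\Delta^{-2d})$ points in the support of $F$. So the terms with $\zeta_1=\zeta_2$ contribute $O(2^{-J}L^4V)$.

If $\zeta_1\ne\zeta_2$ then $\zeta_2/\zeta_1=(a+bi)/W$, where $a^2+b^2=W^2$ and $ab\ne0$ because $\zeta_1,\zeta_2$ are not associates. The sum over one residue class is

$$(5.1)\qquad \sum_{x_1,x_2}\tilde f_1(x_1)\,\tilde f_2(x_2)\,f_1\Big(\frac{ax_1-bx_2}{W}\Big)f_2\Big(\frac{bx_1+ax_2}{W}\Big),$$

where the tilde denotes restriction to a class modulo $\Delta$. All four arguments are integers of size $O(Y)$.

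Take a rational prime $p\asymp Y$ exceeding a large multiple of $Y$. Then (5.1) is unchanged if the functions are transferred to $\mathcal O/p\mathcal O$, and the $U^3$ norm of $g$ on that group is $\asymp\|g\|$. The four linear forms have coefficients in $\mathbb F_p$ and are pairwise independent. We remove three of the functions in turn by Cauchy's inequality, each time along the kernel of the corresponding form, and keep an unrestricted copy of $g$. This is the usual generalized von Neumann inequality, and it bounds (5.1) by $O(X^2L^3\|g\|)$. Summing over the classes gives $O(\Delta^{2d}VL^3\|g\|)$, as required. □

## 6. Proof of Theorem 1

Assume Proposition 2.3. Writing $f=f^\sharp+g$ we split $T(f,f,f,f)$ into the sum of Proposition 4.1 and fifteen sums covered by Proposition 5.1. We choose $C_1$ so that $2^{-J/2}$ outweighs the powers of $L$ in these two propositions. By (4.1) and Proposition 2.3 we have $\Delta^{2d}\|g\|<2^{-J}$. Hence

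$$T(f,f,f,f)\gg VL^{-C}.$$

A solution of (1.1) is counted on the left with weight $O(L^4)$, and all the primes counted are totally positive. By (4.1) this gives (1.2).

The rest of the paper is devoted to Proposition 2.3. The quadric plays no further part.

## 7. Linear and bilinear forms: Preparations

Fix a set of integral ideals $\mathfrak c$ representing the ideal classes. By a *bilinear form of length $M$* we mean a function

$$(7.1)\qquad x\mapsto\sum_{mk=x}\alpha(m)\beta(k),\qquad m\in\mathfrak c,\ |m|\le M,\qquad k\in\mathfrak c^{-1},\ |k|\ll Y/M,$$

with $|\alpha|,|\beta|\le1$ and $M\ll Y^{1/2}$.

LEMMA 7.1. *Let $L\le R\le Y^{1/10}$. Then $g=g_1+g_2+g_3$, where*

(i) *$g_1$ is a linear combination, with coefficients $O(L^C)$, of $O(R^2)$ functions $\phi(x)w_1(x/\nu)$. Here $|\phi|\le1$, $\phi$ has a rational period at most $R^2\,\mathrm N\mathfrak f$, and $w_1$ has bounded support and bounded derivatives of each order;*

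(ii) *$g_2$ is $w(x/\nu)$ times a linear combination, with coefficients $O(L^C)$, of $O(L)$ bilinear forms of length $M\gg R^{1/d}$;*

(iii) *$\sum_x|g_3(x)|\ll Xe^{-\sqrt L}$.*

*Proof.* We replace $\Lambda'$ by the von Mangoldt function of the ideal $(x)$, and $1_{(x,P)=1}$ by the main sum in (2.2). The differences go into $g_3$. Vaughan's identity for ideals reads, in our range,

$$\Lambda=\mu_{\le R}*\log\mathrm N-\mu_{\le R}*\Lambda_{\le R}*1+\mu_{>R}*(\Lambda_{>R}*1),$$

where the subscripts restrict the norm. The first two terms go into $g_1$, as do the terms of (2.2) with $\mathrm N\mathfrak d\le R$.

Since $\chi(x)(\mathrm Nx)^{\beta_0-1}$ is completely multiplicative on ideals, what is left consists of convolutions over $(x)=\mathfrak m\mathfrak k$, with both norms exceeding $R$ and coefficients $O(L)$. We put both norms in dyadic ranges and let $\mathfrak m$ be the factor with the lower range. We also fix the class of $\mathfrak m$, so that $\mathfrak m\mathfrak c$ is principal. For each $\mathfrak m$ choose one generator $m$ of $\mathfrak m\mathfrak c$ whose conjugates all have the same order of magnitude. Then $k=x/m$ lies in $\mathfrak c^{-1}$ and determines $\mathfrak k=k\mathfrak c$. This gives (7.1). □

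Our only Diophantine tool is a form of Vinogradov's lemma.

LEMMA 7.2. *Let $0<\delta<\frac12$, $\epsilon\le\delta^{C}$ and $M\ge\delta^{-C}$, with $C$ sufficiently large. Suppose that*

$$\|\theta_2m^2+\theta_1m+\theta_0\|\le\epsilon$$

*for at least $\delta M^d$ elements $m\in\mathcal O$ with $|m|\le M$. Then there is a positive integer $q\le\delta^{-C}$ such that $\|q\theta_j\|\le\epsilon\,\delta^{-C}M^{-j}$ for $j=1,2$.*

*Proof.* For $K=\mathbb Q$ this is the quadratic case of [GT, Lemma 4.5]. In general there is a line $m=m_0+t$, with $t\in\mathbb Z$ and $|m_0|\ll M$, which contains $\gg\delta M$ of the given points. We apply the rational case in $t$ to each of the $d$ coordinates of $\mathbb T$. This bounds $\|q\theta_2\|$ and $\|q(2\theta_2m_0+\theta_1)\|$, and hence $\|q\theta_1\|$. □

Put $\hat g(\theta)=\sum_xg(x)\psi(\theta x)$.

LEMMA 7.3. *We have $\hat g(\theta)\ll Xz_*^{-c}$ uniformly in $\theta$.*

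*Proof.* Suppose that $|\hat g(\theta)|\ge\delta X$ with $\delta=z_*^{-c_1}$. Apply Lemma 7.1 with $R$ a large power of $1/\delta$. We claim that

$$(7.2)\qquad \|q\theta\|\le Q/Y\quad\text{for some } 1\le q\le Q=(\mathrm N\mathfrak f/\delta)^C,$$

with $C$ independent of $c_1$. If $g_1$ makes a large contribution this follows from Poisson's formula.

If $g_2$ does, we expand $w$ as a Fourier integral. We find a bilinear form and a point $\theta'$, with $|\theta'-\theta|\ll(\delta Y)^{-1}$, such that

$$\Big|\sum_{m,k}\alpha(m)\beta(k)\psi(\theta'mk)\Big|\ge\delta^2X.$$

Apply Cauchy's inequality and sum over $m$ in a box of $\mathfrak c$. It follows that $\theta'h$ is within $\delta^{-C}/M$ of $\mathfrak c^{-1}\mathcal O^\vee$ for at least $\delta^C(Y/M)^d$ differences $h=k-k'$. After multiplication by $\mathrm N\mathfrak c$, Lemma 7.2 gives (7.2).

If $c_1$ is small then $Q^d\le z_*$ by (2.1). We split $\hat g(\theta)$ into classes modulo $q$ and into $Q^{O(1)}$ cubes, so that $\psi(\theta x)$ varies by at most $\delta^2$ on each part. Lemma 2.2 now gives $|\hat g(\theta)|<\delta X$, a contradiction. □

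## 8. The bilinear form with a moving frequency

This section contains the principal step. No property of the coefficients is used beyond their size.

PROPOSITION 8.1. *Let $0<\delta<1/L$, and let (7.1) be a bilinear form of length $M\ge\delta^{-C}$, with $C$ sufficiently large. Let $b$ be a function on $\mathcal O$ with $|b|\le1$, supported in $|y|\le Y$. Let $\mathcal U$ be a set of $u\in\mathcal O$ with $|u|\le2Y$, and let $\xi:\mathcal U\to\mathbb T$ be any function such that*

$$(8.1)\qquad \sum_{u\in\mathcal U}\Big|\sum_{m,k}\alpha(m)\beta(k)\,b(mk+u)\,\psi\big(\xi(u)mk\big)\Big|\ge\delta X^2 .$$

*Then some ball of radius $1/Y$ contains $\xi(u)$ for at least $\delta^CX$ elements $u\in\mathcal U$.*

Put $Z=Y/M$, so $Z\gg M$. We divide the proof into two lemmas. The first converts (8.1) into a relation between values of $\xi$.

LEMMA 8.2. *There are points $\eta(h)\in\mathbb T$, indexed by $h\in\mathfrak c^{-1}$ with $|h|\ll Z$, such that*

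$$(8.2)\qquad \big\|m\big(\xi(u+mh)-\xi(u)\big)-\eta(h)\big\|\le1/Z$$

*for $\gg\delta^6X^2$ triples $(h,u,m)$ with $m\in\mathfrak c$, $|m|\le M$ and $u,u+mh\in\mathcal U$.*

*Proof.* We replace the absolute values in (8.1) by coefficients $c(u)$ supported on $\mathcal U$, and we put $y=mk+u$. Cauchy's inequality in $m,y$ gives

$$\sum_m\sum_{y\in\mathcal O}\Big|\sum_k\beta(k)c(y-mk)\psi\big(mk\,\xi(y-mk)\big)\Big|^2\gg\delta^2X^2Z^d .$$

Square out, write $k'=k-h$, and return to the variable $u=y-mk$. For fixed $h,u,m$ the sum over $k$ is now a value of the trigonometric polynomial

$$B_h(\theta)=\sum_k\beta(k)\bar\beta(k-h)\psi(-k\theta),$$

which is periodic modulo $\mathfrak c\,\mathcal O^\vee$. Precisely,

$$\sum_{h,u,m}\big|B_h\big(m(\xi(u+mh)-\xi(u))\big)\big|\gg\delta^2X^2Z^d .$$

There are $O(X^2)$ triples and $B_h\ll Z^d$. Hence $|B_h|\gg\delta^2Z^d$ for $\gg\delta^2X^2$ triples. By the large sieve inequality the set on which $B_h$ is so large is covered by $O(\delta^{-4})$ balls of radius $1/Z$. We take for $\eta(h)$ the centre of the ball used most often, and reduce modulo $\mathcal O^\vee\supset\mathfrak c\,\mathcal O^\vee$. □

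Call a triple *good* if it satisfies the conditions of Lemma 8.2. Let $\mathfrak M$ be the set of $\theta\in\mathbb T$ such that $\|q\theta\|\le\delta^{-C}/Y$ for some positive integer $q\le\delta^{-C}$, where $C$ is a suitable constant.

LEMMA 8.3. *Suppose that a given $h$ occurs in $\gg\delta^6XM^d$ good triples. Then for $\gg\delta^{48}XM^d$ of them we have $\xi(u+mh)-\xi(u)\in\mathfrak M$.*

The idea is to compare three good triples having the same endpoint $u+mh$. Two of the values of $m$ will differ by a very small rational integer $a$, and this makes $\xi$ linear along the progression to a rough accuracy. The third will be at a large rational distance $A$, and this sharpens the accuracy to about $1/Y$. At that accuracy (8.2) becomes a statement about a quadratic polynomial.

*Proof.* Put $\epsilon=\delta^{C_2}$ and $H=\lfloor\epsilon M\rfloor$, with $C_2$ to be chosen. We cover the range of $m$ by $O(M^d/H)$ disjoint segments $\{m_0+1,\dots,m_0+H\}$. We group the good triples according to the segment and the endpoint $u+mh$. Then $\gg\delta^6XM^d/H$ groups contain at least $\rho H$ values of $m$, where $\rho\asymp\delta^6$.

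In such a group discard the lower half of the values. Discard also the values which exceed their predecessor by more than $4/\rho$; there are at most $\rho H/4$ of these. There remain $\gg\rho H$ values $m$. Each has a predecessor $m-a$ in the group, and $\gg\rho H$ predecessors $m-A$, with

$$(8.3)\qquad 1\le a\le4/\rho,\qquad \rho H/4\le A\le H .$$

Altogether we have $\gg\delta^{18}XM^dH$ configurations and $O(\delta^{-6}H)$ pairs $(a,A)$. We fix the most frequent pair. Then for $\gg\delta^{24}X$ values of $u$ there is a set $\mathcal J$ of $\gg\delta^{24}M^d$ elements $m$ such that the triples

$$(h,u,m),\qquad(h,u+ah,m-a),\qquad(h,u+Ah,m-A)$$

are all good. It is important that these densities do not depend on $\epsilon$.

Fix such a $u$ and put $\phi(m)=\xi(u+mh)-\xi(u)$. Congruences below are modulo $\mathcal O^\vee$. For $m\in\mathcal J$ and $t=a,A$, both $m\phi(m)$ and $(m-t)(\phi(m)-\phi(t))$ are within $1/Z$ of $\eta(h)$. On subtracting we get

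$$(8.4)\qquad \|t\phi(m)+(m-t)\phi(t)\|\le2/Z .$$

By the case $t=a$ we can write

$$(8.5)\qquad a\phi(m)\equiv-(m-a)\phi(a)+e(m),\qquad e(m)\in K_\infty,\quad |e(m)|\le2/Z .$$

Multiply this by $A$ and compare with $a$ times the case $t=A$ of (8.4). We obtain

$$(8.6)\qquad Ae(m)\equiv\gamma m+\gamma'+O(a/Z),$$

where $\gamma,\gamma'$ do not depend on $m$. Since $Ae(m)\ll H/Z\ll\epsilon$ and $a/Z\ll\epsilon$, we have $\|\gamma m+\gamma'\|\ll\epsilon$ on $\mathcal J$. If $C_2$ is large, Lemma 7.2 provides $q\le\delta^{-C_3}$ and $\gamma_1\equiv q\gamma$ with $|\gamma_1|\le\epsilon\,\delta^{-C_3}/M$. Here $C_3$ is independent of $C_2$.

Fix $m_1\in\mathcal J$. By (8.6),

$$qA\big(e(m)-e(m_1)\big)\equiv\gamma_1(m-m_1)+O(qa/Z).$$

Every term here is $O(\epsilon\,\delta^{-C_3})$. We take $C_2>C_3$, so the congruence is an equation in $K_\infty$ and may be divided by $A$. By (8.3) we have $A\ge\delta^CM$. Inserting the result in (8.5) we arrive at

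$$(8.7)\qquad qa\,\phi(m)\equiv\theta_2m+\theta_1+O(\delta^{-C}/Y)\qquad(m\in\mathcal J),$$

with $\theta_1,\theta_2$ independent of $m$.

Now multiply (8.7) by $m$ and use (8.2) once more. This gives

$$\|\theta_2m^2+\theta_1m-qa\,\eta(h)\|\le\delta^{-C}/Z\qquad(m\in\mathcal J).$$

By Lemma 7.2 there is $q'\le\delta^{-C}$ such that $\|q'\theta_j\|\le\delta^{-C}Z^{-1}M^{-j}$ for $j=1,2$. Returning to (8.7) we conclude that $\|q'qa\,\phi(m)\|\le\delta^{-C}/Y$ for all $m\in\mathcal J$. □

*Proof of Proposition 8.1.* By Lemma 8.2 the hypothesis of Lemma 8.3 holds for $\gg\delta^6Z^d$ values of $h$. Hence there is one $u$ such that

$$u+mh\in\mathcal U,\qquad \xi(u+mh)\in\xi(u)+\mathfrak M$$

for $\gg\delta^{54}X$ pairs $(m,h)$. Only $O(X/M^d)$ pairs have $mh=0$. A nonzero $t$ has $O(\tau(\mathrm Nt)^CL^C)$ representations as $mh$. So by Cauchy's inequality, Lemma 2.4 and the assumption $\delta<1/L$, our pairs give at least $\delta^CX$ distinct products. Finally, $\mathfrak M$ is covered by $\delta^{-C}$ balls of radius $1/Y$. □

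## 9. Estimation of $\|g\|$: Conclusion

Put $\delta=\exp(-L^{1/30})$ and suppose, contrary to Proposition 2.3, that $\|g\|^8\ge\delta$. The sum $A(u,\xi)$ vanishes unless $|u|\le2Y$, and

$$A(u,\xi)\ll L^2X,\qquad \int_{\mathbb T}|A(u,\xi)|^2\,d\xi\ll L^4X .$$

Therefore there are a set $\mathcal U$ of at least $\delta^2X$ shifts and frequencies $\xi(u)$ such that

$$(9.1)\qquad |A(u,\xi(u))|\ge\delta X\qquad(u\in\mathcal U).$$

We sum (9.1) over $\mathcal U$ and apply Lemma 7.1 to the factor $g(x)$, leaving $g(x+u)$ as it stands. We take $R=\delta^{-C_4}$ with $C_4$ large.

The contribution of $g_3$ is $O(LX^2e^{-\sqrt L})$. In $g_1$ we expand the periodic factors and the smooth factors into additive characters. By Lemma 7.3 its contribution is $O((R\,\mathrm N\mathfrak f)^CX^2z_*^{-c})$. In view of (2.1) and $z_*\ge\exp(L^{1/20})$, both contributions are $o(\delta^3X^2)$.

Thus $g_2$ contributes at least $\frac12\delta^3X^2$. Expanding $w$ as a Fourier integral merely translates all the $\xi(u)$ by a common amount. So one of the bilinear forms satisfies (8.1) for a translate of $\xi$, with $\delta^4$ in place of $\delta$ and with $b$ a multiple of $g$. If $C_4$ is large enough, Proposition 8.1 applies.

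On subdividing the ball which it provides, we find a point $\xi_0$ lying within $\delta^2/Y$ of $\xi(u)$ for at least $\delta^CX$ elements $u\in\mathcal U$. The gradient of $A(u,\xi)$ in $\xi$ is $O(YL^2X)$, so (9.1) gives $|A(u,\xi_0)|\ge\frac12\delta X$ for these $u$. By Parseval's formula and Lemma 7.3,

$$\delta^{C}X^3\le\sum_u|A(u,\xi_0)|^2=\int_{\mathbb T}|\hat g(\theta)|^2\,|\hat g(\theta+\xi_0)|^2\,d\theta\ll L^2X^3z_*^{-2c}.$$

This is impossible for large $Y$. Proposition 2.3 follows, and with it Theorem 1. □
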